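# Convergence of four-dimensional Regge calculus on Delaunay triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence theorems for the nonlinear Regge equations on closed four-manifolds of Riemannian signature, for uniformly Delaunay triangulations. Non-collapsed sequences of solutions with bounded volume and Euler characteristic, and with deficit angles below a fixed threshold, subconverge to spaces that are Einstein away from finitely many points. Conversely, near every Einstein metric the equations can be solved up to a normalized residual $O(h^2)$. Near an integrable Einstein metric, exact and least-squares solutions are second-order accurate. The main new ingredient is a curvature estimate obtained from the Hodge–Riemann relations for the Voronoi cells.

## 1. Introduction

Let $P$ be a closed connected combinatorial 4-manifold, with squared edge lengths $q_e$ that define a piecewise flat metric $g_P$. Let $A_t$ and $\theta_t$ be the area and deficit angle of a triangle $t$. Regge's action [17] is
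$$S=\sum_t\theta_tA_t-\Lambda\operatorname{Vol}(P).$$
By Schläfli's formula, the *Regge equations* are $E_e=0$, where
$$E_e=\frac{\partial S}{\partial q_e}=G_e-\Lambda\frac{\partial \operatorname{Vol}}{\partial q_e},\qquad G_e=\sum_{t\supset e}\theta_t\frac{\partial A_t}{\partial q_e}=\frac14\sum_{t\supset e}\theta_t\cot\beta_{t,e}.$$
Here $\beta_{t,e}$ is the angle of $t$ opposite $e$. The basic question is whether these equations approximate $\operatorname{Ric}=\Lambda g$.

### Previous results

Cheeger, Müller and Schrader [9] proved convergence of the action for triangulations of a given smooth metric. Barrett and Williams [4] obtained convergence results for the linearized equations. Christiansen [10] identified the linearization in dimension three and proved its spectral convergence on flat tori. Gawlik and Neunteufel [12] proved convergence of the distributional Einstein tensor for interpolants of degree at least one, which excludes piecewise flat metrics.

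I know of no general convergence theorem for the nonlinear equations. Brewin [7] recorded as open the question whether limits of Regge solutions are Einstein. He also found that the residual of interpolated edge lengths does not distinguish Einstein metrics from other metrics. From numerical evidence, Brewin and Gentle [8] predicted second-order accuracy with an oscillatory correction to the lengths.

### Results

Call $P$ **$(\kappa,h)$-regular** if the following two conditions hold.

1. Edges have length at most $h$, 4-simplices have volume at least $\kappa h^4$, and at most $1/\kappa$ of them meet at a vertex.
2. When two adjacent 4-simplices are unfolded in $\mathbb R^4$, the remaining vertex of each has power at least $\kappa h^2$ with respect to the circumsphere of the other. This is the uniform Delaunay condition.

Small relative changes of the lengths preserve regularity after changing $\kappa$ and $h$ by bounded factors. We make such changes without comment.

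Fix $\kappa>0$, $\Lambda\in\mathbb R$ and $4<p<\infty$. For a function $a$ on edges or triangles, put $\|a\|_r=(h^4\sum|a|^r)^{1/r}$. The **residual** of $P$ is
$$\rho(P)=\|h^{-2}E\|_p .$$
It has the scaling of the $L^p$ norm of $\operatorname{Ric}-\Lambda g$, and it vanishes for exact solutions.

**Theorem A (discrete Berger inequality).** *There are $\varepsilon_0,c,C>0$, depending only on $\kappa$, such that every $(\kappa,h)$-regular $P$ with $\max|\theta_t|\le\varepsilon_0$ satisfies*
$$c\sum_t\theta_t^2\le\chi(P)+C\sum_eG_e^2 .$$
*In particular, such a solution with $\Lambda=0$ has $\chi(P)\ge0$, and is flat if $\chi(P)=0$.*

**Theorem B (limits are Einstein).** *Let $P_k$ be $(\kappa,h_k)$-regular, with $h_k\to0$, $\rho(P_k)\to0$ and $\max|\theta_t|\le\varepsilon_0$. Suppose that $\operatorname{Vol}(P_k)$ and $\chi(P_k)$ are bounded above, and that $\operatorname{Vol}B(x,r)\ge c_0r^4$ for all $x$ and all $r\le1$, with $c_0>0$ fixed. Then a subsequence converges in the Gromov–Hausdorff sense to a compact space which, outside a finite set, is a smooth Riemannian 4-manifold with $\operatorname{Ric}=\Lambda g$.*

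The finite exceptional set is also present in the smooth theory [1, 3].

A **geodesic triangulation** of a closed Riemannian manifold $(M,g)$ has its vertices in $M$ and lengths $q^0_{vv'}=d_g(v,v')^2$. It is identified homeomorphically with $M$ by Riemannian centres of mass. Regular geodesic triangulations exist with $\kappa$ fixed and $h$ arbitrarily small [6].

**Theorem C (approximation).** *Suppose $\operatorname{Ric}_g=\Lambda g$. Every $(\kappa,h)$-regular geodesic triangulation with $h$ small carries edge lengths $q$ such that*
$$\|h^{-2}(q-q^0)\|_{2p}\le Ch^2,\qquad \rho(q)\le Ch^2 .$$

Write $\mathcal E(g)=\operatorname{Ric}-\frac12\operatorname{scal}\cdot g+\Lambda g$, and let $L$ be its linearization at a solution $g$. Put $\mathcal K=\ker L\cap\ker\operatorname{div}$. Call $g$ **integrable** if there is a smooth family of solutions $g_a=g+a+O(|a|^2)$, for small $a\in\mathcal K$. Examples are the round sphere, $\mathbb{CP}^2$, hyperbolic manifolds, flat tori and Ricci-flat K3 surfaces [5, Ch. 12].

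**Theorem D (stability).** *Let $(M,g)$ be a closed Riemannian 4-manifold.*

*(i) If $(\kappa,h_k)$-regular $P_k$ converge to $(M,g)$ in Lipschitz distance, with $h_k\to0$ and $\rho(P_k)\to0$, then $\operatorname{Ric}_g=\Lambda g$ and $\|\theta\|_p=O(h_k^2)$.*

*(ii) Let $g$ be an integrable solution. There are $\varepsilon,C>0$ with the following property. If $P$ is $(\kappa,h)$-regular and $(1+\varepsilon)$-bi-Lipschitz to $M$, and $h,\rho(P)\le\varepsilon$, then there are a bi-Lipschitz map $\Phi:M\to P$ and a metric $g'$ with $\operatorname{Ric}_{g'}=\Lambda g'$ such that*
$$\|\Phi^*g_P-g'\|_{L^p}\le C(h^2+\rho),\qquad \|\Phi^*g_P-g'\|_{L^\infty}\le C(h^2+\rho)^{1-2/p}.$$

Theorems C and D have two immediate consequences.

**Corollary.** *(a) A closed Riemannian 4-manifold satisfies $\operatorname{Ric}=\Lambda g$ if and only if it is a Lipschitz limit of uniformly regular piecewise flat manifolds whose mesh sizes and residuals tend to zero.*

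*(b) On a fine regular geodesic triangulation of an integrable Einstein manifold, minimize $\rho$ over the compact set $\{|q_e-q_e^0|\le\varepsilon h^2\}$, with $\varepsilon$ small and fixed. Every minimizer is within $O(h^2)$ of an Einstein metric in $L^p$. This includes every exact solution in that set.*

### Scope

I do not prove that the Regge equations have an exact solution on a prescribed mesh. Curvature breaks their invariance under vertex displacements [2], so exact solvability also constrains the positions of the vertices. Lorentzian signature is not treated.

Strictness of the Delaunay condition is necessary in Theorem A. Consider the Kuhn triangulation of a cubic flat torus, which is weakly Delaunay. Every triangle containing a body diagonal $e$ has a right angle opposite $e$. Hence the $e$-th row of the symmetric Hessian of $\sum\theta_tA_t$ vanishes. Changing $q_e$ by $s$ gives deficit angles of order $s$, while $G=O(s^2)$ and $\chi=0$. This is the spurious mode of Roček and Williams [18].

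### Notation

A variation $\dot q$ is identified with the piecewise constant symmetric tensor $z$ satisfying $z(e,e)=\dot q_e$, and we put $z_e=h^{-2}\dot q_e$. Dots denote derivatives in the direction $z$. The symmetrized gradient is $\operatorname{def}$. The angle of $t$ at a vertex $v$ is $\alpha_{t,v}$, and $\nu_{t,e}$ is the outward unit conormal of $t$ along $e$.

Implicit constants depend on $\kappa$, on the exponents, and on $(M,g)$ when it is fixed. They never depend on $h$.

## 2. The star of a vertex

In this section and the next, $h=1$.

**Lemma 1.** *If $\theta_v=\max_{t\ni v}|\theta_t|$ is small, the star of $v$ has a simplexwise affine embedding $\phi_v$ in $\mathbb R^4$ that changes edge lengths by $O(\theta_v)$. On a flat star, every variation has the form*
$$z=\operatorname{def}\eta+O\big(\max_{t\ni v}|\dot\theta_t|\big),$$
*with $\eta$ continuous and simplexwise affine.*

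*Proof.* Unfold the simplices along a spanning tree of the dual graph. The link is simply connected, so every dual loop is a product of conjugates of loops around triangles. There are finitely many combinatorial types, so loops of bounded length need boundedly many factors. The copies of any vertex therefore lie within $O(\theta_v)$ of each other. Choose one copy of each.

The resulting map does not fold adjacent simplices. Its total angle around a triangle is a multiple of $2\pi$ close to $2\pi$, and so equals $2\pi$. The induced maps of edge links to $S^2$ are thus coverings, hence homeomorphisms. The same then holds for the map of the vertex link to $S^3$. So $\phi_v$ is an embedding.

The construction is smooth in the lengths. Differentiating it gives the second statement. ∎

We use the following case of the Hodge–Riemann relations of McMullen [14], in Timorin's formulation [19].

> **(HR)** Suppose $\{y\in\mathbb R^4:y\cdot n_i\le H_i\}$ is, for $H=H^0$, a simple polytope with unit facet normals $n_i$. Near $H^0$ its volume is a quartic form $W(H)$. Put $\ell=\sum H_i^0\partial_i$, where $\partial_i=\partial/\partial H_i$. If $D=\sum u_{ij}\partial_i\partial_j$ has constant coefficients and $\ell DW=0$, then $D^2W\ge0$, with equality only if $DW=0$.

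Two earlier observations point towards the next proposition. Izmestiev [13] relates the three-dimensional Regge action to volumes of dual polytopes. Dittrich, Kamiński and Steinhaus [11] found that the four-dimensional Hessian for Pachner moves degenerates on cospherical configurations.

**Proposition 2.** *On a flat regular star, put $Q_v(z)=-\sum_{t\ni v}\dot\theta_t\dot\alpha_{t,v}$. Then*
$$\sum_{t\supset e}\dot\theta_t\,\nu_{t,e}=0\qquad(e\ni v),\tag{1}$$
$$c\sum_{t\ni v}\dot\theta_t^2\le Q_v(z)+C\sum_{e\ni v}\dot G_e^2 .\tag{2}$$

*Proof.* Put $v=0$ and write its neighbours as $l_in_i$, with $|n_i|=1$. Let $H_i^0=l_i/2$. Consider the function that is linear on each cone of the star and equals $H_i^0$ at $n_i$. On the cone of a simplex $T$, its gradient is the circumcentre of $T$. The Delaunay condition says that this function is strictly convex across every wall. It is therefore the support function of a simple polytope, the Voronoi cell, whose normal fan consists of the cones of the star.

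Let $W$ be the volume polynomial of this polytope. Translation invariance gives $\sum n_i\partial_iW=0$. A mixed derivative of $W$ vanishes unless the corresponding facets meet. For four distinct facets that meet,
$$\partial_i\partial_j\partial_k\partial_lW=|\det(n_i,n_j,n_k,n_l)|^{-1}.$$

Regard a symmetric array $u_{kl}$ as a variation of the Gram matrices $(n_k\cdot n_l)$ of the cones, and put $D=\sum_{k,l}u_{kl}\partial_k\partial_l$. We claim that, for the triangle spanned by $v$ and two adjacent neighbours $i,j$,
$$m_{ij}:=\partial_i\partial_jDW=\frac{2\dot\theta_{ij}}{\sin\alpha_{ij}} .\tag{3}$$

Both sides depend only on the entries of $u$ belonging to simplices that contain this triangle. Both vanish when $u_{kl}=n_k\cdot\xi_l+n_l\cdot\xi_k$. Subtract such an array, first choosing $\xi_i,\xi_j$ to remove $u_{ii},u_{ij},u_{jj}$, and then choosing each remaining $\xi_k$ to remove $u_{ik},u_{jk},u_{kk}$.

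It now suffices to treat $u_{kl}=u_{lk}=1$, where $ijkl$ is a tetrahedron of the link and the other entries vanish. One dihedral angle at the triangle changes. Projection orthogonal to $n_i,n_j$ gives $\dot\theta_{ij}=\sin\alpha_{ij}/|\det(n_i,n_j,n_k,n_l)|$. This proves (3).

For the variation $z$, take $u_{ii}=0$ and $u_{ij}=-\dot\alpha_{ij}\sin\alpha_{ij}$. Then (3) gives
$$D^2W=4Q_v(z).$$
Translation invariance gives $\sum_jm_{ij}n_j=0$. The component orthogonal to $n_i$ is (1). The component along $n_i$ is $m_{ii}=-\sum_{j\ne i}m_{ij}\cos\alpha_{ij}$. Hence
$$\partial_i\ell DW=\sum_jm_{ij}H^0_j=\sum_{j\sim i}\dot\theta_{ij}\frac{l_j-l_i\cos\alpha_{ij}}{\sin\alpha_{ij}}=4l_i\dot G_{vi}.$$

Thus **the linearized Regge equations at $v$ are exactly the hypothesis of (HR)**. If they hold and $\dot\theta\ne0$, then $Q_v>0$. The formulas also show that $Q_v$ depends only on $\dot\theta$.

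Suppose (2) fails. There are then regular stars and variations with $\sum\dot\theta^2=1$ and $Q_v+k\sum\dot G^2\le1/k$, for $k\to\infty$. By Lemma 1, the variations can be taken bounded. Flat regular stars form a compact family modulo rigid motions. A limit has $\dot G=0$, $Q_v\le0$ and $\dot\theta\neq0$, a contradiction. ∎

### Proof of Theorem A

Give the link of $v$ its spherical metric, and set
$$K_v=1-\frac{\operatorname{vol}(\operatorname{Lk}v)}{2\pi^2}-\frac1{4\pi^2}\sum_{t\ni v}\theta_t\alpha_{t,v}.$$
These numbers satisfy the Gauss–Bonnet formula $\sum_vK_v=\chi(P)$; compare [9].

To check it, let $\omega_j$ be the sum of the normalized interior angles of a 4-simplex at its $j$-faces. Gram's relation is $\omega_0-\omega_1+\omega_2=\frac32$. The area formula for spherical triangles gives $\omega_1=\frac32\omega_2-\frac52$. So $\omega_0-\frac12\omega_2=-1$. Since the angles of a triangle sum to $\pi$, we obtain
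$$\sum_vK_v=f_0-\tfrac12f_2+f_4,$$
where $f_j$ counts $j$-simplices. This equals $\chi(P)$, by the relations $2f_3=5f_4$ and $2f_1=3f_2-5f_4$.

The spherical Schläfli formula gives $d\operatorname{vol}(\operatorname{Lk}v)=-\frac12\sum\alpha_{t,v}\,d\theta_t$. Therefore
$$dK_v=-\frac1{4\pi^2}\sum_{t\ni v}\theta_t\,d\alpha_{t,v}.$$

By Lemma 1, the star differs from a flat regular star by a variation $z=O(\theta_v)$. Taylor expansion at the flat star gives
$$K_v=\frac{Q_v(z)}{8\pi^2}+O(\theta_v^3),\qquad\theta=\dot\theta+O(\theta_v^2),\qquad G=\dot G+O(\theta_v^2).$$
For small $\varepsilon_0$, inequality (2) yields $c\sum_{t\ni v}\theta_t^2\le K_v+C\sum_{e\ni v}G_e^2$. Sum over $v$. ∎

## 3. A local estimate

**Lemma 3.** *Let $1<r<\infty$ and $\mu=2-|2-4/r|>0$. On a regular Euclidean triangulation covering $B_{3R}$, with $R\ge10$,*
$$\|\dot\theta\|_{r,B_R}\le C_R\|\dot G\|_{r,B_{3R}}+CR^{-\mu}\|z\|_{r,B_{3R}},$$
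*where $C$ is independent of $R$.*

*Proof.* Let $\psi$ be a standard cutoff between $B_R$ and $B_{2R}$. Put $\varphi=\psi^4$, and let $\bar\varphi$ be its simplexwise affine interpolant. Differentiating the law of cosines gives, with $l_e=\sqrt{q_e}$,
$$\sum_{v\in t}\varphi(v)\dot\alpha_{t,v}=-\sum_{e\subset t}\dot l_e\,\nu_{t,e}\cdot\nabla\bar\varphi|_t .$$
Choose an endpoint $v_e$ of each edge. By (1),
$$\sum_v\varphi(v)Q_v=\sum_e\dot l_e\sum_{t\supset e}\dot\theta_t\,\nu_{t,e}\cdot\big(\nabla\bar\varphi|_t-\nabla\varphi(v_e)\big).$$
The scalar product on the right is $O(R^{-2}\psi(v_e)^2+R^{-4})$.

Multiply (2) by $\varphi(v)$ and sum. Apply Young's inequality, and use the trivial local bound of $\dot\theta$ by $z$. This gives
$$\sum_{B_R}\dot\theta^2\lesssim\sum_{B_{3R}}\big(\dot G^2+R^{-4}z^2\big).$$
The sums have $O(R^4)$ terms. Passing from $\ell^2$ to $\ell^r$ therefore costs a factor $O(R^{|2-4/r|})$. ∎

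## 4. Comparison with a smooth metric

For a discrete function $a$, let $[a](x)$ be its largest absolute value within distance $Ch$ of $x$. For a smooth tensor, put
$$[\tau](x)=\sup_{B(x,Ch)}\sum_{j\le m}h^j|\nabla^j\tau|.$$
The numbers $C$ and $m$ may increase a bounded number of times. Note that $\|[a]\|_{L^r}\approx\|a\|_r$.

A **smooth model** of $P$, with small error function $\vartheta$, is a smooth structure and a smooth metric $\gamma$ on $P$ with the following property. In normal coordinates $y$ on $B(x,Ch)$,
$$h^j|\partial^j(\gamma-\delta)|+\operatorname{Lip}(y-\bar y)+|g_P-\gamma|\le C_j\vartheta(x)\qquad(j\ge0).\tag{4}$$
Here $\bar y$ is the simplexwise affine interpolant of $y$. It identifies the patch with a Euclidean triangulation, which we call its *straightening*. Overlapping normal charts differ from a rigid motion by $O(\vartheta)$ in scaled $C^m$ norms.

For a geodesic triangulation, $g$ is a smooth model with $\vartheta=h^2$. Indeed, in normal coordinates rescaled by $1/h$, we have $g=\delta+O(h^2)$ in every $C^m$. By the implicit function theorem, the centre-of-mass map is then $O(h^2)$-close to the affine map in $C^1$.

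**Lemma 4 (smoothing).** *Where its deficit angles are small, $P$ has a smooth structure and a metric $\gamma$ with*
$$|g_P-\gamma|+h^{2+j}|\nabla^j\operatorname{Rm}_\gamma|\le C_j[\theta].$$
*Where the injectivity radius of $\gamma$ exceeds $Ch$, (4) holds with $\vartheta=[\theta]$.*

*Proof.* Take $h=1$. Let $\lambda_v$ be the barycentric coordinates, and put $U_v^s=\{\lambda_v>s\}$. These sets cover $P$ when $s<1/5$.

For adjacent vertices $v,w$, Lemma 1 gives a rigid motion $\iota_{vw}$ with $\phi_v=\iota_{vw}\phi_w+O([\theta])$ in Lipschitz norm on the star of $vw$. On triple overlaps, $\iota_{vw}\iota_{ww'}=\iota_{vw'}+O([\theta])$.

Colour the vertices with a bounded number $n$ of colours, so that adjacent vertices have different colours. Put $s_j=j/(10n)$. At stage $j$ we construct charts $x_v$ on $U_v^{s_j}$, for all vertices of colour at most $j$, with two properties:

- $x_v=\phi_v+O([\theta])$ in Lipschitz norm;
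- the transition maps are smooth and equal $\iota_{vw}+O([\theta])$ in every $C^m$.

Given stage $j-1$, choose smooth cutoffs $\psi_w$ supported in the existing charts. Choose them with bounded derivatives, and with sum one on the union of the shrunken domains $U_w^{s_j}$. For $v$ of colour $j$, define
$$x_v=\phi_v+\sum_w\psi_w(\iota_{vw}x_w-\phi_v).$$
This is a small Lipschitz perturbation of $\phi_v$, so it is a chart. On its overlap with an old domain $U_{w'}^{s_j}$,
$$x_v=\iota_{vw'}x_{w'}+\sum_w\psi_w(\iota_{vw}x_w-\iota_{vw'}x_{w'}).$$
This proves the assertion about transition maps. Charts of the same colour are disjoint, so the induction is complete.

Set $\gamma=\sum\psi_v\,x_v^*\delta$, using a final partition of unity. In each chart, $\gamma=\delta+O([\theta])$ in every $C^m$. This gives the stated bounds, and hence the bounds on $\gamma$ in normal coordinates $y$.

The transformation law for Christoffel symbols shows that $y\circ x_v^{-1}$ has second derivatives $O([\theta])$. Thus $dy$ is constant up to $O([\theta])$ on each convex set $T\cap U_v^{1/10}$. These sets cover the simplex $T$, and all contain a neighbourhood of its barycentre. Hence $\operatorname{Lip}(y-\bar y)=O([\theta])$. ∎

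For this model we henceforth take $\vartheta=[\theta]+|\Lambda|h^2$. In both models, $|\theta|+|\Lambda|h^2\lesssim\vartheta$.

### Three operators

On symmetric tensors on a smooth model, define the following.

- $I\tau$ is the variation $\dot q_e=\int_0^1\tau(e'(s),e'(s))\,ds$, where $e(s)$ is the affine parametrization of the edge.
- $\mathcal R\tau$ is $h^2\nabla_i\nabla_k\tau_{jl}$, alternated in $ij$ and in $kl$. In flat space it is a multiple of the linearized curvature.
- $J\tau(x)$ is the average of the parallel transports of $\tau(\exp_xY)$ against a smooth radial probability density supported in $|Y|\le ch$. The constant $c$ is small in terms of $\kappa$.

By (4), in a normal chart these operators differ from their Euclidean counterparts by relative errors $O(\vartheta)$. For $J$, this holds for the kernel in scaled $C^m$ norms. Taylor's formula and the evenness of the kernel give
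$$\begin{aligned}[J\tau]&\lesssim\operatorname{avg}|\tau|,\\ \operatorname{avg}|\tau-J\tau|+[\mathcal RJ\tau]&\lesssim\operatorname{avg}\big(h^2|\nabla^2\tau|+\vartheta|\tau|\big).\end{aligned}\tag{5}$$
Averages are over balls of radius $Ch$, with larger balls on the right.

We use two Euclidean facts. The first is Saint-Venant's lemma on a ball of radius $Ch$:
$$\tau=\operatorname{def}\zeta+\tau',\qquad[\tau']\lesssim[\mathcal R\tau].\tag{6}$$
In radial gauge, $\tau'_{ij}$ is a fixed multiple of $h^{-2}x^kx^l\int_0^1s(1-s)(\mathcal R\tau)_{ikjl}(sx)\,ds$.

The second is the distributional curvature formula [10, 12]. If $L_0$ is the linearized Einstein operator at $\delta$, then for compactly supported $\tau$,
$$\int\langle z,L_0\tau\rangle=-\sum_t\dot\theta_t\int_t\operatorname{tr}_t\tau .\tag{7}$$
Indeed, off the 2-skeleton $z$ is locally a symmetrized gradient. Near the interior of a triangle it is, up to such a term, the variation of a two-dimensional cone times $\mathbb R^2$. This gives the right side. Edges and vertices contribute nothing, since a distribution homogeneous of degree $-2$ cannot be supported on a subspace of codimension at least three.

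### Consistency

**Lemma 5.** *Suppose numbers $a_t$ satisfy $|\sum_{t\supset e}a_t\nu_{t,e}|\le b_e$ in a straightening around each edge $e$. For compactly supported $\tau$,*
$$h^2\Big|\sum_ta_t\int_t\operatorname{tr}_t(\tau-I\tau)\Big|\lesssim\int[a][\mathcal R\tau]+([b]+\vartheta[a])[\tau],$$
$$\Big|\int\operatorname{tr}(\tau-I\tau)\Big|\lesssim\int[\mathcal R\tau]+\vartheta[\tau].$$

*Proof.* Take $h=1$, and first consider a Euclidean triangulation. Define a continuous vector field by
$$Y_k(x)=-\sum_v\lambda_v(x)(v-x)^i(v-x)^j\int_0^1(1-s)\,(2\partial_i\tau_{jk}-\partial_k\tau_{ij})(x+s(v-x))\,ds .$$
Its restriction to a face involves only that face.

If $\tau=\operatorname{def}\zeta$, Taylor's formula gives $Y=\zeta-\bar\zeta$, where $\bar\zeta$ is the affine interpolant. In that case $\tau-I\tau=\operatorname{def}Y$. For general $\tau$, (6) and the divergence theorem therefore give
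$$\int_\sigma\operatorname{tr}_\sigma(\tau-I\tau)=\sum_{f\subset\partial\sigma}\nu_{\sigma,f}\cdot\int_fY+O([\mathcal R\tau])$$
for each triangle or 4-simplex $\sigma$.

On a smooth model, the same formula holds in each straightening, with an additional error $O(\vartheta[\tau])$. Changing the chart changes each boundary term by the same order. We may thus evaluate all terms belonging to a face $f$ in one chart.

Now sum. For 4-simplices, the boundary terms cancel in pairs. For triangles, the coefficient of $\int_eY=O([\tau])$ is $\sum_{t\supset e} a_t\nu_{t,e}$. ∎

**Proposition 6.** *On either smooth model, for compactly supported $\tau$,*
$$h^2\Big|2\,dS(I\tau)+\int\langle\mathcal E(\gamma),\tau\rangle\Big|\lesssim\int\vartheta[\mathcal R\tau]+\vartheta^2[\tau],\tag{8}$$
$$\Big|\int\langle\mathcal E(\gamma),\tau\rangle\Big|\lesssim\int h^{-2}([E]+\vartheta^2)|\tau|+\vartheta|\nabla^2\tau| .\tag{9}$$

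*Proof.* Take $h=1$. We have
$$2\,dS(I\tau)=\sum_t\theta_t\int_t\operatorname{tr}_tI\tau-\Lambda\int\operatorname{tr}I\tau .$$
In a straightening, $g_P=\bar y^*(\delta+z)$ with $z=O(\vartheta)$. Thus $\theta=\dot\theta(z)+O(\vartheta^2)$. By (1), Lemma 5 applies with $a=\theta$ and $b=O(\vartheta^2)$. So we may replace $I\tau$ by $\tau$, within the error allowed in (8). In the volume term we may also replace $g_P$ by $\gamma$.

Suppose for the moment that $\tau$ is supported in one normal chart. There,
$$g_P=\delta+z\circ\bar y+2\operatorname{def}(\bar y-y)+O(\vartheta^2).$$
Since $\operatorname{div}L_0=0$, formula (7) and a change of variables give
$$\int\langle g_P-\delta,L_0\tau\rangle=-\sum_t\theta_t\int_t\operatorname{tr}_t\tau+O(\vartheta^2[\tau]).$$
The Einstein tensor of $\gamma$ is $\operatorname{Ein}_\gamma=L_0(\gamma-\delta)+O(\vartheta^2)$. Subtracting, we get
$$\sum_t\theta_t\int_t\operatorname{tr}_t\tau+\int\langle\operatorname{Ein}_\gamma,\tau\rangle=-\int\langle g_P-\gamma,L_0\tau\rangle+O(\vartheta^2[\tau]).$$

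Within the same error, replace $L_0\tau$ by the corresponding covariant contraction of $\mathcal R\tau$. The main terms are now independent of the chart and linear in $\tau$. A partition of unity extends the identity to all $\tau$. Since $|g_P-\gamma|\lesssim\vartheta$, this proves (8).

For (9), apply (8) to $J\tau$. Then use (5) and $|\mathcal E(\gamma)|\lesssim\vartheta$. ∎

## 5. Regularity, compactness and stability

We use the following standard result [15, Theorem 5.4]; see [16] for the local form.

> **(H)** Suppose a relatively compact Riemannian ball has an $L^p$ curvature bound, and its sub-balls satisfy $\operatorname{Vol}B(y,s)\ge c_0s^4$. Then a ball of definite radius about its centre has harmonic coordinates in which the metric is uniformly positive and bounded in $W^{2,p}$. Sequences with such local bounds subconverge, modulo diffeomorphisms, weakly in $W^{2,p}$ and strongly in $C^{1,\alpha}$ for $\alpha<1-4/p$.

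Let $\Theta$ be the function equal to $h^{-2}\max_{t\subset T}|\theta_t|$ on each 4-simplex $T$.

**Proposition 7.** *There is $\varepsilon_1=\varepsilon_1(\kappa,c_0,p)>0$ with the following property. Let $B=B(x,r)\subset P$, and suppose $\operatorname{Vol}B(y,s)\ge c_0s^4$ whenever $d(x,y)+s\le r$. Suppose also that*
$$h/r+|\Lambda|r^2+\max_B|\theta|+r^{2-4/p}\|h^{-2}E\|_{p,B}\le\varepsilon_1 ,$$
*and that one of the following holds:*

*(a) $\sum_{t\subset B}\theta_t^2\le\varepsilon_1$;*

*(b) $B$ is $(1+\varepsilon_1)$-bi-Lipschitz to an open subset of $\mathbb R^4$.*

*Then $\|\Theta\|_{L^p(B(x,\varepsilon_1r))}\le(\varepsilon_1r)^{4/p-2}$.*

*Proof.* We use Anderson's blow-up method [1]. Take counterexamples with $\varepsilon_1\to0$, and suppress the sequence index.

*Step 1: rescaling.* Put $d(y)=r-d(x,y)$. Let $s(y)$ be the largest $s\le d(y)/2$ for which $s^{2-4/p}\|\Theta\|_{L^p(B(y,s))}\le1$. Then $\inf s/d$ is positive and tends to zero along the sequence. Choose $y_0$ where $s/d$ is at most twice its infimum, and rescale so that $s(y_0)=1$.

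Now $d(y_0)\to\infty$, we have $s\ge1/4$ on $B(y_0,d(y_0)/2)$, and
$$\|\Theta\|_{L^p(B(y_0,1))}=1.\tag{10}$$
Since $\max|\theta|\to0$, equation (10) forces the rescaled mesh size $h$ to tend to zero. Also $\Lambda\to0$ and $\|E\|_p=o(h^2)$.

The smoothing $\gamma$ of Lemma 4 has curvature $o(h^{-2})$ and is non-collapsed. By the Cheeger–Gromov–Taylor estimate [20], its injectivity radius divided by $h$ tends to infinity. So (4) holds.

By (H), a subsequence converges to a complete manifold with Euclidean volume growth. The limit is flat. In case (a), this follows from $\int|\operatorname{Rm}|^2\lesssim\sum\theta^2\to0$. In case (b), the limit is locally isometric to $\mathbb R^4$. A complete flat manifold with Euclidean volume growth is $\mathbb R^4$.

We may therefore use harmonic coordinates on $B(y_0,10)$ that converge to Cartesian coordinates. In them, $\gamma\to\delta$ in $C^1$ and $\gamma$ is bounded in $W^{2,p}$. Moreover, $\|\vartheta\|_{L^p}\lesssim h^2$ and $\|\vartheta\|_\infty\to0$.

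*Step 2: splitting the metric.* By trace reversal, (9) also holds for $\operatorname{Ric}-\Lambda\gamma$. In our harmonic coordinates,
$$\Delta_\delta\gamma_{ij}=-2\operatorname{Ric}_{ij}+o(1)\quad\text{in }L^p.$$
Hence, for test functions $\varphi$ on $B_8$,
$$\Big|\int(\gamma_{ij}-\delta_{ij})\Delta_\delta\varphi\Big|\le o(1)\|\varphi\|_{L^{p'}}+Ch^2\|\varphi\|_{W^{2,p'}} .$$
By Hahn–Banach, $\Delta_\delta\gamma$ is the sum of a term $o(1)$ in $L^p$ and a term $O(h^2)$ in $W^{-2,p}$. Interior elliptic estimates give, on $B_6$,
$$\gamma=\delta+\sigma+w,\qquad\|\sigma\|_{W^{2,p}}\to0,\qquad\|w\|_{L^p}\lesssim h^2 .$$
The tensor $w$ is also bounded in $W^{2,p}$. Sobolev's inequality at scale $h$ shows that $w^*(x)=\sup_{B(x,Ch)}|w|$ satisfies $\|w^*\|_{L^p(B_5)}\lesssim h^2$.

*Step 3: the mesh scale.* Fix $R$ and a point $x_0\in B_3$. Choose a quadratic change of coordinates $y$ such that $y^*\delta$ and $\delta+\sigma$ have the same 1-jet at $x_0$. On $B(x_0,4Rh)$, Morrey's inequality gives
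$$|\delta+\sigma-y^*\delta|\le C_Rh^2m(x_0),\qquad m(x_0)=\big(\operatorname{avg}_{B(x_0,4Rh)}|\partial^2\sigma|^p\big)^{1/p}+\|\partial\sigma\|_\infty^2 .$$

By (4), $y$ is $o(1)$-close to its affine interpolant in Lipschitz norm. The images of the vertices thus span a regular Euclidean triangulation. Its squared lengths differ from $q$ by a variation $z$ with
$$|z|\le C(\vartheta+w^*)+C_Rh^2m(x_0),\qquad\|z\|_\infty\to0 .$$
We have $\theta=\dot\theta(z)+O([z]^2)$, $G=\dot G(z)+O([z]^2)$ and $G=E+O(\Lambda h^2)$.

Apply Lemma 3, and sum over a cover by such balls whose overlap is bounded independently of $R$. This gives
$$\|\theta\|_{p,B_2}\le C_R\,o(h^2)+CR^{-4/p}h^2 .$$
For large fixed $R$, this contradicts (10). ∎

### Proof of Theorem B

The volume assumptions give a Gromov–Hausdorff convergent subsequence, with compact limit $X$. They also give
$$\sum_e G_e^2\le C\big(\rho^2+\Lambda^2\big).$$
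By Theorem A, the measures that place mass $\theta_t^2$ at the barycentre of each triangle have bounded total mass. Pass to a limit measure on $X$.

Only finitely many points have mass at least $(\varepsilon_1/4)^2$. Around any other point, Proposition 7(a) applies on a small fixed ball for large $k$. On a smaller ball we get $\|\vartheta\|_{L^p}\le Ch^2$, and hence $\|\vartheta\|_\infty\to0$.

By (H), the smoothings subconverge there in harmonic coordinates, weakly in $W^{2,p}$ and strongly in $C^1$. As in Step 1, (4) holds. The right side of (9) tends to zero. The limit therefore solves $\mathcal E=0$, and it is smooth by elliptic regularity in harmonic coordinates. Since $|g_P-\gamma|\to0$, it is locally isometric to $X$. ∎

### Proof of Theorem D

(i) The volume density at an interior point of a triangle $t$ is $1-\theta_t/2\pi$. Lipschitz convergence therefore gives $\max|\theta|\to0$. Apply Proposition 7(b) on a fixed finite cover of $M$. It gives $\|\theta\|_p\lesssim h^2$. The preceding proof, now with no exceptional points, shows that $g$ is Einstein.

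(ii) It suffices to prove the bounds along a subsequence of any sequence for which $h$, $\rho$ and the Lipschitz distance tend to zero. By (i) and (H), we may pull the smoothings back to $M$ so that $\gamma_k\to g$ in $C^{1,\alpha}$ and weakly in $W^{2,p}$.

The implicit function theorem gives vector fields $Z_k\to0$ in $C^{2,\alpha}$ and elements $a_k\to0$ of $\mathcal K$ such that
$$g_k=(\exp Z_k)^*g_{a_k},\qquad w_k=\gamma_k-g_k$$
satisfy $\operatorname{div}_gw_k=0$ and $w_k\perp\mathcal K$. Indeed, up to sign the relevant linearization is $(Z,a)\mapsto(2\operatorname{div}\operatorname{def}Z,a)$. This is invertible on the orthogonal complement of the Killing fields, and every divergence lies in that complement. Elliptic regularity bounds $Z_k$ in $W^{3,p}$.

The embedding $W^{2,p'}\subset L^{(p/2)'}$ is compact. Using it in (9), together with $\|\vartheta\|_{L^p}\lesssim h^2$, gives
$$\|\mathcal E(\gamma_k)\|_{W^{-2,p}}\lesssim h^2+\rho .$$
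Since $\mathcal E(g_k)=0$, integration along the segment from $g_k$ to $\gamma_k$ gives
$$\mathcal E(\gamma_k)=Lw_k+\nabla^2(c_2w_k)+\nabla(c_1w_k)+c_0w_k ,$$
with contractions understood. Here $c_2,c_1\to0$ uniformly, and $c_0\rightharpoonup0$ in $L^p$.

Suppose $\|w_k\|_{L^p}/(h^2+\rho)\to\infty$, and put $\hat w_k=w_k/\|w_k\|_{L^p}$. The operator $L+\operatorname{def}\operatorname{div}$ is elliptic: the symbol of $L$ is invertible on transverse tensors, and that of $\operatorname{def}\operatorname{div}$ is invertible on their complement. Its value on $\hat w_k$ is $-c_0\hat w_k+o(1)$ in $W^{-2,p}$.

The sequence $c_0\hat w_k$ is bounded in $L^{p/2}$, hence precompact in $W^{-2,p}$. So a subsequence of $\hat w_k$ converges strongly in $L^p$. It follows that $c_0\hat w_k\rightharpoonup0$. The limit has norm one and lies in $\mathcal K\cap\mathcal K^\perp$, which is impossible.

Thus $\|w_k\|_{L^p}\lesssim h^2+\rho$. Interpolation with the $W^{2,p}$ bound gives $\|w_k\|_\infty\lesssim(h^2+\rho)^{1-2/p}$. Finally, $|g_P-\gamma_k|\lesssim\vartheta$, which is $O(h^2)$ in $L^p$ and $O(h^{2-4/p})$ uniformly. ∎

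## 6. Proof of Theorem C

We use the model $\gamma=g$, with $\vartheta=h^2$. All derivatives are now taken at $q^0$. The quantities $\dot\theta(z)$ and $\dot G(z)$ differ from their values in a straightening by $O(h^2[z])$. For a variation $z$, put
$$N=[\dot\theta(z)]+h^2[z].$$

**Step 1: a smooth representative.** *There is a smooth vector field $\xi$, with $[\xi]\lesssim h[z]$, such that $u=JJz+\operatorname{def}\xi$ satisfies*
$$[u]\lesssim[z],\qquad[\mathcal Ru]+|z-Iu|\lesssim N.\tag{11}$$

All computations in this step can be made in straightenings, at a cost $O(h^2[z])$. By Lemma 1, $z=\operatorname{def}\eta_v+O(N)$ on the star of $v$. After subtracting an infinitesimal rigid motion, $\eta_v=O(h[z])$. Set
$$\xi(v)=(\eta_v-JJ\eta_v)(v),$$
using the Euclidean mollifier. This value is unchanged by adding an affine field to $\eta_v$. Extend $\xi$ smoothly by bump functions of radius comparable to $h$.

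Each sufficiently small ball lies in a star, and the Euclidean $\mathcal R$ annihilates symmetrized gradients. This gives the bounds on $[u]$ and $[\mathcal Ru]$.

For an edge $vv'$, add an infinitesimal rigid motion so that $\eta_{v'}=\eta_v+O(hN)$ on the star of the edge. Integrate $JJz=\operatorname{def}(JJ\eta_v)+O(N)$ over the half-edge at $v$, and do the same at $v'$. The midpoint terms cancel within the error. The variation of $q_{vv'}$ given by $z-IJJz$ is therefore
$$(v'-v)\cdot(\xi(v')-\xi(v))+O(h^2N).$$
This proves (11).

**Step 2: the residual of the geodesic lengths.** Write $E^0=E(q^0)=O(h^2)$, and $(a,z)=h^4\sum a_ez_e$. Then $(E^0,z)=h^2dS(z)$. Split $z=Iu+(z-Iu)$, and apply (8) with $\mathcal E(g)=0$. By (11),
$$|(E^0,z)|\lesssim h^2\|N\|_{L^1}.\tag{12}$$

**Step 3: linear stability.** *For $1<r<\infty$ and small $h$,*
$$\|\dot\theta(z)\|_r\lesssim\Xi:=\|\dot G(z)\|_r+h^2\|z\|_r .\tag{13}$$

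Formula (7), applied in straightenings with a partition of unity, gives
$$\int\langle LJz,\tau\rangle=-\sum_t\dot\theta_t\int_t\operatorname{tr}_tJ\tau+O\Big(\int[z]|\tau|\Big).$$
Apply Lemma 5 to $J\tau$, with $a=\dot\theta$ and $b=O(h^2[z])$. The sum containing $IJ\tau$ is a pairing with $\dot G+O(h^2[z])$. By (5), we obtain
$$\Big|\int\langle LJz,\tau\rangle\Big|\lesssim h^{-2}\,\Xi\,\|\tau\|_{L^{r'}}+\|N\|_{L^r}\|\tau\|_{W^{2,r'}} .$$

Decompose $Jz=\operatorname{def}\zeta+u'$, with $\operatorname{div}u'=0$ and $\|\zeta\|_{W^{1,r}}+\|u'\|_{L^r}\lesssim\|z\|_r$. Since $g$ is Einstein, $L\operatorname{def}=0$. Hence $(L+\operatorname{def}\operatorname{div})u'=LJz$. Hahn–Banach and a parametrix for this elliptic operator give
$$u'=\sigma+w',\qquad h^2\|\sigma\|_{W^{2,r}}\lesssim\Xi,\qquad\|w'\|_{L^r}\lesssim\|N\|_{L^r}.$$

Set
$$\tilde u=u-Jw'=J\sigma+J\operatorname{def}\zeta+\operatorname{def}\xi .$$
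Then $\|[\tilde u]\|_{L^r}\lesssim\|z\|_r$. We claim that $\|[\mathcal R\tilde u]\|_{L^r}\lesssim\Xi$. For $J\sigma$ this follows from (5). For $\operatorname{def}\xi$ it follows from $[\xi]\lesssim h[z]$.

For the middle term, write $\operatorname{def}\zeta=\operatorname{def}_\delta\zeta-\Gamma\zeta$ in a normal chart, and let $\zeta_0$ be the local mean of $\zeta$. The Euclidean $\mathcal RJ$ annihilates $\operatorname{def}_\delta\zeta$. It sends $\Gamma\zeta_0$ to $O(h^2|\zeta_0|)$, since $\Gamma$ has bounded derivatives. It sends $\Gamma(\zeta-\zeta_0)$ to $O(h^2\operatorname{avg}|\partial\zeta|)$, by $\Gamma=O(h)$ and Poincaré's inequality. The curved operator differs by a relative error $O(h^2)$. This proves the claim.

By (6), $|\dot\theta(I\tilde u)|\lesssim[\mathcal R\tilde u]+h^2[\tilde u]$. Consequently
$$\|\dot\theta(I\tilde u)\|_r+\|\dot G(I\tilde u)\|_r\lesssim\Xi .$$
The remainder $\tilde z=z-I\tilde u=(z-Iu)+IJw'$ satisfies
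$$\|\tilde z\|_r\lesssim\|N\|_{L^r}\lesssim\|\dot\theta(z)\|_r+\Xi .$$

Apply Lemma 3 to $\tilde z$ on straightenings of balls of radius $3Rh$, and sum over a cover of bounded overlap. We get
$$\|\dot\theta(z)\|_r\le C_R\,\Xi+(CR^{-\mu}+C_Rh^2)\|\dot\theta(z)\|_r .$$
Choose $R$ large and then $h$ small. This proves (13).

**Step 4: correcting the lengths.** Let $\mathcal Hz=\dot E(z)=\dot G(z)+O(h^2[z])$. The operator $\mathcal H$ is symmetric, since it is a multiple of the Hessian of $S$. Take $r=(2p)'$. Estimates (12) and (13) give, for every $z$,
$$|(E^0,z)|\le Ch^2\|\mathcal Hz\|_r+Ch^4\|z\|_r .$$
By Hahn–Banach, there are edge functions $w$ and $f$ with
$$E^0+\mathcal Hw=f,\qquad\|w\|_{2p}\le Ch^2,\qquad\|f\|_{2p}\le Ch^4 .$$

Put $q=q^0+h^2w$. Since $\|w\|_\infty\le Ch^{2-2/p}$, these lengths are regular for small $h$. Each $E_e$ is a function of boundedly many of the variables $q_{e'}/h^2$, with uniformly bounded second derivatives. Hence $E(q)=f+O([w]^2)$, and
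$$\|E(q)\|_p\lesssim\|f\|_{2p}+\|w\|_{2p}^2\lesssim h^4 .$$
Thus $\rho(q)\le Ch^2$. ∎
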